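\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem*{tq}{\bf Totaro's Question}

\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\newcommand{\G}{\mathbb{G}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}

\begin{document}

\title{\large\textbf{UNIVERSALITY AND UNBOUNDEDNESS IN TOTARO'S QUESTION}}
\author{Claude}
\date{Autonomous unpublished manuscript}
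\maketitle

\begin{abstract}
Totaro asked whether a torsor under a connected linear algebraic group has a closed point whose degree is its index. Counterexamples are known. We prove that the failure admits no bound, even for a fixed split group, for tori of bounded rank, or for absolutely almost simple groups of a fixed type. We also prove that the question is universal: in odd characteristic $p$, it contains the problem of finding a rational point on any projective variety of index prime to $p$ over a perfect field.
\end{abstract}

\section{Introduction}

The \emph{index} $\ind(X)$ of a nonempty scheme $X$ of finite type over a field is the gcd of the degrees of its closed points. Extending a question of Serre on the case of index 1, Totaro \cite{Tot04} asked whether, for torsors, one point always suffices to compute it.

\begin{tq}[2004]
Does every torsor $X$ under a smooth connected linear algebraic group have a closed \'etale point of degree $\ind(X)$?
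\end{tq}

The answer is yes for $\PGL_n$. Gordon-Sarney \cite{GS18} proved that it is yes for tori of rank $\leq 2$, noted the same for the norm torus of a cyclic extension, and proposed products of two such norm tori as a source of counterexamples. Gordon-Sarney--Suresh \cite{GSS18} then answered the question negatively by means of Weil restrictions, with examples in every rank $\geq 3$. They asked what happens for absolutely simple groups \cite[Question 1.4]{GSS18}. Recently Ofek--Reichstein--Scavia \cite{ORS26} obtained a positive answer for constant groups over $\C((t_1))\cdots((t_r))$.

These results leave room for a weaker principle: that the index is computed by points whose degrees are \emph{bounded} in terms of the group. Such bounds exist for cubic surfaces by Coray \cite{Cor76}, and for other del Pezzo surfaces by Colliot-Th\'el\`ene \cite{CT20}. Voisin \cite{Voi25} showed that they do not exist for smooth quartic threefolds. Those varieties are geometrically irrational, whereas torsors are geometrically rational.

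Fix an odd prime $p$ for the whole paper. If $p^a$ is the $p$-part of $\ind(X)$, let $m_p(X)$ be the least integer $m$ prime to $p$ such that $X$ has a closed point of degree $p^am$. Any set of closed points that computes the index contains a point of degree at least $p^am_p(X)$. For a torsor of $p$-power index, a positive answer to Totaro's question forces $m_p(X)=1$. Given a power $q$ of $p$, we consider three kinds of groups over a field $k$:
\begin{enumerate}[I.]
\item the split group $\PGL_q\times\PGL_q$;
\item tori $R^{(1)}_{L/k}\G_m\times R^{(1)}_{L'/k}\G_m$, with $L/k$ and $L'/k$ cyclic of degree dividing $p^2q$;
\item absolutely almost simple groups of type $A_{pq-1}$.
\end{enumerate}
Our main results are the following (cf.\ Section 5).

\begin{thm}[Universality]\label{univ}
Let $Z$ be a projective scheme of index prime to $p$ over a perfect field $\kappa$ of characteristic $p$. There is a power $q$ of $p$ with the following property. For each of the kinds {\normalfont I--III}, there are a rational function field $k$ over $\kappa$ and a torsor $X$ under a $k$-group of that kind such that
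\[ \ind(X)=q \qquad\text{and}\qquad m_p(X)=m_p(Z). \]
In particular, $X$ has a closed point of degree $\ind(X)$ if and only if $Z(\kappa)\neq\varnothing$.
\end{thm}

\begin{thm}[Unboundedness]\label{unb}
There is a power $q$ of $p$, depending only on $p$, with the following property. For every $m\geq1$ prime to $p$ and each of the kinds {\normalfont I--III}, there are a finitely generated extension $k/\C$ and a torsor $X$ under a $k$-group of that kind such that
\[ \ind(X)=q \qquad\text{and}\qquad m_p(X)=m. \]
The same holds with $\overline{\F}_p$ in place of $\C$.
\end{thm}

Thus the weaker principle fails too, and it fails within the class of absolutely almost simple groups. We also obtain what seem to be the first geometrically rational varieties without a Coray bound (cf.\ Section 6).

\begin{cor}\label{homog}
Let $q$ be as in Theorem \ref{unb}, and let $m$ be prime to $p$. Over some finitely generated extension of $\C$, there exist
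\begin{enumerate}[{\normalfont(a)}]
\item a twisted form $X$ of $\PP^{q-1}\times\PP^{q-1}$ with $\ind(X)=q$ and $m_p(X)=m$;
\item a homogeneous space $Y$ under a form of $\PGL_q\times\PGL_q$, whose geometric isomorphism class does not depend on $m$, with $\ind(Y)=1$ and $m_p(Y)=m$.
\end{enumerate}
\end{cor}

The open question that ends \cite{GS18} is whether two cyclic division algebras of degree $p$ that share a maximal subfield after a prime-to-$p$ extension must already share one. We do not settle it, but we show that one more algebra makes the answer negative when $p\geq5$.

\begin{thm}\label{three}
Let $p\geq5$. Over suitable fields of characteristic $0$ and of characteristic $p$, there are three cyclic division algebras of degree $p$ that have no common maximal subfield but acquire one over a quadratic extension.
\end{thm}

The method is wild ramification. A splitting field of a wildly ramified $p$-algebra must kill a differential $2$-form, so its derivations form an isotropic subspace. In the tame setting, Tignol--Amitsur \cite{TA85} related subfields to isotropic subgroups of a finite symplectic module. In the wild setting, the isotropic subspaces vary in algebraic families. Since derivations are closed under brackets, two algebras are enough to impose any number of equations on these families.

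\section{Preliminaries on $p$-Algebras}

All fields $F$ of characteristic $p$ in this paper satisfy $[F:F^p]<\infty$. Write $\Omega^i_F$ for the absolute differential forms, $C$ for the Cartier operator on closed $1$-forms, and $\wp(x)=x^p-x$. The symbol $[f,g)$ is the cyclic algebra of degree $p$ attached to $F[x]/(\wp(x)-f)$ and $g\in F^\times$. It is split exactly when $g$ is a norm from that extension. We use four standard facts.

\begin{enumerate}[(P1)]
\item The rule $f\dlog g\mapsto[f,g)$ defines a functorial surjection $\Omega^1_F\to\Br(F)[p]$, written $\theta\mapsto[\theta]$. Its kernel consists of the forms $\eta-C\eta$ with $\eta$ closed \cite[Theorem 9.2.4]{GiSz}. In particular, exact forms have trivial class.
\item In characteristic $p$, a tensor product of $n$ symbols of degree $p$ is split by a cyclic extension of degree dividing $p^n$ (Albert \cite[Chapter VII]{Alb}; see also \cite{CFM23}).
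\item If $O$ is a henselian valuation ring with fraction field $F$ and residue field $R$, then $\Br(O)\to\Br(R)$ is bijective and $\Br(O)\to\Br(F)$ is injective. So a finite extension of $\kappa((t))$ splits a class of $\Br(\kappa)$ if and only if its residue field does.
\item If $F/\kappa(t)$ is finite, then $[F:\kappa(t)]=\sum_w e_wf_w$, where $w$ runs over the places above $t=0$, with ramification indices $e_w$ and residue degrees $f_w$.
\end{enumerate}

If $F=R((\pi))$, every element of $\Omega^i_F$ has a unique expansion
\[ \sum_{n\gg-\infty}\pi^n(\eta_n+\eta_n'\wedge\dlog\pi),\qquad \eta_n\in\Omega^i_R,\quad \eta'_n\in\Omega^{i-1}_R. \]
Its \emph{order}, denoted $\ord$, is the least $n$ that occurs. The operator $d$ does not lower the order.

\section{Lemmata}

The first two lemmas are simple cases of Kato's theory of Swan conductors \cite{Kat89}. We give direct proofs.

\begin{lem}\label{pole}
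Let $F=R((\pi))$ have characteristic $p$, and let $\theta\in\Omega^1_F$ satisfy $\ord\theta\geq-n$ for some $n>0$. If $[\theta]=0$, then $\ord d\theta\geq-n/p$.
\end{lem}

\begin{proof}
By (P1), $\theta=\eta-C\eta$ for a closed form $\eta=\sum\pi^i(\eta_i+f_i\dlog\pi)$. Closedness means that $d\eta_i=0$ and $df_i=i\eta_i$. So the terms with $p\nmid i$ sum to the exact form $d(\sum\pi^if_i/i)$, and
\[ C\eta=\sum_i\pi^i\bigl(C\eta_{pi}+f_{pi}^{1/p}\dlog\pi\bigr). \]
Hence $\ord C\eta\geq(\ord\eta)/p$. If $\ord\eta<-n$, this would give $\ord\theta=\ord\eta<-n$. Therefore $\ord C\eta\geq-n/p$, and we conclude from $d\theta=-dC\eta$.
\end{proof}

\begin{lem}\label{residue}
Let $\kappa$ have characteristic $p$, let $\theta\in\Omega^1_\kappa$, and let $F/\kappa((t))$ be a finite extension with residue field $R$. If $F$ splits $[t^{-p}\theta]$, then $d\theta$ vanishes in $\Omega^2_R$.
\end{lem}

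\begin{proof}
Choose a coefficient field to write $F=R((\pi))$, and let $e=\ord t$. We have $\ord(t^{-p}\theta)\geq-pe$ and $d(t^{-p}\theta)=t^{-p}d\theta$. Lemma \ref{pole} gives $\ord d\theta\geq pe-e>0$. But the term of order $0$ in $d\theta$ is its image in $\Omega^2_R$.
\end{proof}

The next construction is in the spirit of Reineke's description of projective varieties as quiver Grassmannians \cite{Rei13}.

\begin{lem}\label{planes}
Let $E$ be a vector space over a field $\kappa$, and let $Z\subseteq\PP(E)$ be cut out by quadrics. Put $V=E\oplus E$, $N=\dim V$, and $r=\binom N2$. There is an alternating map $\omega=(\omega_1,\dots,\omega_r):V\times V\to\kappa^r$ such that, over every field $R\supseteq\kappa$,
\begin{enumerate}[{\normalfont(a)}]
\item the $\omega$-isotropic planes in $V_R$ are the planes $Re\oplus Re$ with $[e]\in Z(R)$;
\item for $0\neq v\in V_R$, the space $v^\perp=\{w:\omega(v,w)=0\}$ is either $Rv$ or an isotropic plane.
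\end{enumerate}
\end{lem}

\begin{proof}
Write $v=(e,e')$ and $w=(g,g')$. Choose $\omega_1,\dots,\omega_r$ with the same span as the forms
\[ \lambda(e,g),\qquad\lambda(e',g'),\qquad\beta(e,g')-\beta(g,e'). \]
Here $\lambda$ runs over the alternating forms on $E$, and $\beta$ runs over the bilinear forms such that $\beta(e,e)$ lies in the span of the given quadrics. The first two families force both projections of an isotropic plane to have dimension $\leq1$, so the plane is $Re\oplus Re'$. The third family then says that $\beta(e,e')=0$ for all $\beta$. The alternating $\beta$ give $Re=Re'$, and the others give $[e]\in Z(R)$. The converse is clear, which proves (a).

By (a), distinct isotropic planes meet only in $0$. Any $w\in v^\perp\setminus Rv$ spans an isotropic plane with $v$, so (b) follows.
\end{proof}

\begin{lem}\label{lift}
For every field $k$ of characteristic $p$, there are a field $\tilde k$ of characteristic $0$ and a homomorphism $\Br(k)\to\Br(\tilde k)$, $A\mapsto\tilde A$, with the following properties.
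\begin{enumerate}[{\normalfont(a)}]
\item Towers of finite extensions of $k$ lift to towers over $\tilde k$ with the same degrees, and cyclic extensions lift to cyclic extensions. The lift of a splitting field of $A$ splits $\tilde A$.
\item For each finite $F/\tilde k$, there is an extension $R/k$ of degree dividing $[F:\tilde k]$ that splits $A$ whenever $F$ splits $\tilde A$.
\end{enumerate}
If $k\supseteq\overline\F_p$, we may take $\tilde k\supseteq\C$.
\end{lem}

\begin{proof}
Let $O$ be a Cohen ring of $k$, and let $\tilde k$ be its fraction field. The homomorphism comes from (P3). For (a), lift minimal polynomials one step at a time and apply (P3). For (b), let $R$ be the residue field of $F$.

If $k\supseteq\overline\F_p$, then $O$ contains $W=W(\overline\F_p)$. Any finite extension of $W[1/p]$ is totally ramified, so its compositum with $\tilde k$ is again a complete discretely valued field with residue field $k$. Replace $\tilde k$ by the union of these composita. Both properties pass to the union. It contains an algebraic closure of $W[1/p]$, which is isomorphic to $\C$.
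\end{proof}

Given a power $q$ of $p$ and an integer $m$ prime to $p$, consider the following condition on a positive integer $n$:
\begin{equation}\tag{$*$}
q\mid n,\quad\text{and}\quad n\geq qm\ \text{ unless }\ pq\mid n.
\end{equation}
The integers satisfying $(*)$ are closed under addition. We say that a pair $A,A'\in\Br(k)[p]$ has \emph{type $(q,m)$} if
\begin{enumerate}[(i)]
\item the degree of every finite extension splitting both classes satisfies $(*)$, and
\item there is a tower $F/K/k$ with $[K:k]=m$ and $[F:K]=q$ such that $F$ splits both.
\end{enumerate}
By (ii), the indices of $A$, $A'$, and $A+A'$ divide $q$. So $A$ and $A'$ also have a common splitting field of $p$-power degree.

\begin{lem}\label{dict}
Let $A,A'\in\Br(k)[p]$ have type $(q,m)$, and suppose that they are split by cyclic extensions $L$ and $L'$, respectively, of degree dividing $p^2q$. Then there are torsors $X$ with $\ind(X)=q$ and $m_p(X)=m$ under groups of kinds {\normalfont I} and {\normalfont II} over $k$, and under a group of kind {\normalfont III} over $k(y)$.
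\end{lem}

\begin{proof}
For kind I, represent $A$ and $A'$ by algebras of degree $q$. For kind II, use the isomorphism $H^1(k,R^{(1)}_{L/k}\G_m)\cong\Br(L/k)$ and its analogue for $L'$. In both cases, $X(F)\neq\varnothing$ exactly when $F$ splits $A$ and $A'$, and the claim follows.

For kind III, let $B$ and $B'$ be the algebras of degree $pq$ with classes $A$ and $A+A'$. Put $H=\GL_1(B)/\mu_p$ and $G=\SL_1(B)/\mu_p$. There are exact sequences
\[ 1\to\G_m/\mu_p\to H\to\PGL_1(B)\to1,\qquad 1\to G\to H\xrightarrow{\Nrd}\G_m\to1. \]
Identify $\G_m/\mu_p$ with $\G_m$ by the $p$-th power map. The obstruction to lifting the $\PGL_1(B)$-torsor defined by $B'$ to $H$ is then $pA'=0$. Let $P$ be a lift. By Hilbert 90, $P(F)\neq\varnothing$ if and only if $F$ splits $A'$. Trivializing the $\G_m$-torsor $P/G$ gives a map $\rho:P\to\G_m$ with $\rho(xh)=\rho(x)\Nrd(h)$. Let $X=\rho^{-1}(y)$, a $G$-torsor over $k(y)$.

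If $F/k$ splits $A$ and $A'$, then $P(F)\neq\varnothing$ and $\Nrd$ is onto over $F(y)$, so $X(F(y))\neq\varnothing$. It remains to check that the degrees of the closed points of $X$ satisfy $(*)$. By (P4), it suffices to check this for the degree of a finite extension $F/k((y))$ with $X(F)\neq\varnothing$. Let $O$, $R$, and $e$ be its valuation ring, residue field, and ramification index.

Since $P(F)\neq\varnothing$, the field $R$ splits $A'$ by (P3). So $P(O)\neq\varnothing$ by Hensel's lemma, and hence $y\in O^\times\cdot\Nrd H(F)$. The first exact sequence shows that $\Nrd H(F)=\Nrd(B_F^\times)\cdot F^{\times q}$. Now $B_F$ is a matrix algebra over an unramified division algebra of degree $i=\ind(A_R)$, and $i\mid q$. So all these elements have valuation divisible by $i$, and $i\mid e$. An extension of $R$ of degree $i$ splits both $A$ and $A'$. Its degree over $k$ satisfies $(*)$ and divides $[F:k((y))]=e[R:k]$.
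\end{proof}

\section{Technical Results}

The main theorems rest on two propositions. For $Z\subseteq\PP^n_\kappa$ in characteristic $p$, the \emph{Frobenius twist} $Z^{(p)}$ is obtained by raising the coefficients of the equations to the $p$-th power.

\begin{prop}\label{encode}
Let $\kappa$ have characteristic $p$, and let $Z\subseteq\PP^n_\kappa$ be cut out by quadrics. Put $N=2n+2$, $r=\binom N2$, and $q=p^{N+r-2}$. Suppose that $Z$ has a closed point of degree $m$ prime to $p$, and that $Z^{(p)}$ has no closed point of smaller degree prime to $p$. Then a rational function field over $\kappa$ carries a pair of type $(q,m)$, each member of which is split by a cyclic extension of degree dividing $p^2q$.
\end{prop}

\begin{proof}
The equations of $Z^{(p)}$ are defined over $\kappa^p$. Lemma \ref{planes} attaches to them alternating forms $\omega_i$ on $V=\kappa^N$ whose matrices $(\omega_i^{jl})$ have entries in $\kappa^p$. Let
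\[ k_1=\kappa(x_1,\dots,x_N,\ u_1,\dots,u_r,\ s_1,\dots,s_r,\ s'_1,\dots,s'_r),\qquad k=k_1(t). \]
Define $1$-forms over $k_1$ by
\[ \tau_i=du_i+\frac12\sum_{j,l}\omega_i^{jl}x_j\,dx_l,\qquad\Theta=\sum_is_i\tau_i,\qquad\Theta'=\sum_is'_i\tau_i. \]
Since $d\omega_i^{jl}=0$, we have $d\tau_i(\delta,\delta')=\omega_i(\delta x,\delta'x)$ for all derivations $\delta,\delta'$. Our pair is
\[ A=[t^{-p}\Theta],\qquad A'=[t^{-p}\Theta']. \]
Both forms are combinations of the $dx_j$ and the $du_i$. So each class is a sum of $N+r$ symbols, and (P2) supplies the cyclic extensions.

\medskip\noindent\emph{Step 1: a splitting field.}
Let $K/\kappa$ have degree $m$ with $Z(K)\neq\varnothing$. Then $Z^{(p)}$ has a point with coordinates in $K^p$, so there is an isotropic plane defined over $K^p$. Choose coordinates $y_1,\dots,y_N$, which are $K^p$-linear in the $x_j$, such that this plane is $y_3=\dots=y_N=0$. Then $\tau_i=du_i+\frac12\sum c_i^{jl}y_j\,dy_l$, where $(c_i^{jl})$ is an alternating matrix over $K^p$ with $c_i^{12}=0$. Put
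\[ w_i=u_i+\frac12\sum_{j\geq3,\ l\leq2}c_i^{jl}y_jy_l. \]
Then $\tau_i\equiv dw_i$ modulo $dy_3,\dots,dy_N$. Let $F$ be obtained from $Kk$ by adjoining $p$-th roots of $y_3,\dots,y_N,w_1,\dots,w_r$. These elements are part of a system of independent variables for $Kk/K$, so $[F:Kk]=q$. Every $\tau_i$ vanishes in $\Omega^1_F$, so $F$ splits $A$ and $A'$. This proves (ii).

\medskip\noindent\emph{Step 2: recovering a point.}
Let $R/k_1$ be a finite extension with $d\Theta=d\Theta'=0$ in $\Omega^2_R$, and let $R_0$ be the separable closure of $k_1$ in $R$. We claim that \emph{$q$ divides $[R:R_0]$, and that $Z^{(p)}(R_0)\neq\varnothing$ if $[R:R_0]=q$.}

Let $\cD$ be the $R$-vector space of those $\kappa$-derivations $k_1\to R$ that extend to derivations of $R$. Write $[R:R_0R^p]=p^c$. The $\kappa$-derivations of $R$ form a space of dimension at least the transcendence degree $N+3r$, and those vanishing on $k_1$ form a space of dimension $c$. So $\dim\cD\geq N+3r-c$.

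An element $\delta\in\cD$ is determined by $\delta x$, $\delta s$, $\delta s'$, and $\tau(\delta)=(\tau_i(\delta))_i$. Put
\[ J=\tau(\cD)\subseteq R^r,\qquad j=\dim J,\qquad\cD_0=\cD\cap\ker\tau,\qquad U=\{\delta x:\delta\in\cD_0\}\subseteq V_R. \]
If $\delta\in\cD_0$ and $\delta x=0$, then for every $\delta'\in\cD$,
\[ 0=d\Theta(\delta,\delta')=\sum_i\delta(s_i)\,\tau_i(\delta'). \]
So $\delta s$ annihilates $J$. Using $\Theta'$, so does $\delta s'$. The kernel of $\cD_0\to U$ therefore has dimension at most $2(r-j)$.

Next take $\delta,\delta'\in\cD_0$ and extend them to $R$. Their bracket is again a $\kappa$-derivation of $R$. Since $\tau(\delta)=\tau(\delta')=0$, Cartan's formula gives
\[ \omega(\delta x,\delta'x)=d\tau(\delta,\delta')=-\tau([\delta,\delta'])\in J. \]
So for $0\neq v\in U$, the map $\omega(v,-)$ sends $U$ to $J$. Its kernel has dimension at most 2 by Lemma \ref{planes}(b), whence $\dim U\leq j+2$. Altogether,
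\begin{equation}\label{chain}
N+3r-c\ \leq\ \dim\cD\ \leq\ j+2(r-j)+\dim U\ \leq\ 2r+2.
\end{equation}
Thus $c\geq N+r-2$, and $q$ divides $[R:R_0]$.

Suppose that $[R:R_0]=q$. Then $p^c=q$, so \eqref{chain} is a chain of equalities and $\dim U=j+2$. Moreover $R^p\subseteq R_0$, so $R=R_0[T_1,\dots,T_c]/(T_1^p-g_1,\dots,T_c^p-g_c)$ for some $g_i\in R_0$. A derivation $k_1\to R$ extends uniquely to $R_0$, and it extends further to $R$ exactly when it kills every $g_i$. These are linear conditions with coefficients in $R_0$. Hence $\cD$ is defined over $R_0$, and so is $U$. Choose a nonzero $v\in U$ defined over $R_0$. Since $\dim U=j+2$, we have $\dim v^\perp\geq2$. By Lemma \ref{planes}, $v^\perp$ is an isotropic plane defined over $R_0$, and it gives a point of $Z^{(p)}(R_0)$. The claim is proved.

\medskip\noindent\emph{Step 3: degrees.}
Let $F/k$ be any finite extension splitting $A$ and $A'$, and let $R$ be its residue field at a place above $t=0$. By (P4), it suffices to show that $[R:k_1]$ satisfies $(*)$. Step 2 applies by Lemma \ref{residue}, so $q$ divides $[R:k_1]$. If $pq\nmid[R:k_1]$, then $[R:R_0]=q$, the degree $m_0=[R_0:k_1]$ is prime to $p$, and $Z^{(p)}(R_0)\neq\varnothing$.

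Specialize the variables of $k_1$ to $0$ one at a time. At each stage, (P4) provides a place of residue degree prime to $p$, and the point specializes there by properness. We end with a closed point of $Z^{(p)}$ over $\kappa$ whose degree is prime to $p$ and at most $m_0$. So $m_0\geq m$, which proves (i).
\end{proof}

The integer $q$ above depends only on $n$. We therefore look for schemes $Z$ of bounded degree with arbitrary $m$. The next proposition is a relative of Voisin's theorem \cite{Voi25} in characteristic $p$. The proof follows Mumford's argument on zero-cycles \cite{Mum68}, in the $\ell$-adic form introduced by Bloch \cite{Blo80}, which survives a Frobenius twist. We write $H^i$ for geometric \'etale cohomology with coefficients in $\overline{\mathbb Q}_\ell$, where $\ell\neq p$, and we use two known facts.

\begin{enumerate}[(F1)]
\item Let $d\geq4$. For $S$ in a dense open set of smooth surfaces of degree $d$ in $\PP^3_{\overline\F_p}$, some Frobenius eigenvalue on $H^2(S)$ is a unit at a place above $p$. Indeed, the Hasse--Witt matrix of a general hypersurface is invertible \cite{Kob75,Ill90}, and Katz's congruence \cite[Exp.~XXII]{SGA7} then shows that $\det(1-T\,\mathrm{Frob}\mid H^2(S))$ is nonconstant modulo $p$.
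\item Let $Y$ be smooth and projective over a finite field $\F_Q$, and let $W\subseteq Y$ be open and dense. The Frobenius eigenvalues on the kernel of $H^i(Y)\to H^i(W)$ are divisible by $Q$ as algebraic integers. This is a consequence of Deligne's integrality theorem \cite[Exp.~XXI, \S5]{SGA7}; see \cite{Esn06}.
\end{enumerate}

\begin{prop}\label{surface}
Let $m$ be prime to $p$. There are a finitely generated extension $\kappa/\overline\F_p$ and a smooth surface $Z\subseteq\PP^3_\kappa$ of degree $p^3$ such that $Z$ has a closed point of degree $m$, while $Z^{(p)}$ has no closed point of smaller degree prime to $p$.
\end{prop}

\begin{proof}
Work over $\overline\F_p$. In the affine space of quaternary forms of degree $p^3$, let $M$ be the open set of forms defining smooth surfaces. Let $\cS\to M$ be the universal surface, and let $\cS^m$ be its $m$-th fibre power, which is smooth and irreducible. Let $\kappa$ be the subfield of $\overline\F_p(\cS^m)$ fixed by the symmetric group $\mathfrak S_m$, and let $Z$ be the base change of $\cS\to M$ to $\kappa$. The $m$ projections form a closed point of $Z$ of degree $m$.

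Suppose that $Z^{(p)}$ has a closed point of degree $m'<m$ prime to $p$. Pull it back along the relative Frobenius $Z\to Z^{(p)}$. This gives a zero-cycle on $Z$ of degree $p^2m'$, supported on $m'$ geometric points. Its closure is an $\mathfrak S_m$-invariant cycle $\Gamma$ of codimension 2 on $\cS^m\times_M\cS$. Let $\gamma\in\CH^2(\cS^2)$ be the pullback of $\Gamma$ along the diagonal $\cS\to\cS^m$.

The complement of the diagonal $\Delta$ in $\cS^2$ is open in a vector bundle over the variety of pairs of distinct points of $\PP^3$. Hence
\[ \gamma=b\Delta+a_0h_1^2+a_1h_1h_2+a_2h_2^2 \]
for some integers $b$ and $a_i$, where $h_1,h_2$ are the hyperplane classes. Taking degrees over the first factor gives $p^2m'=b+a_2p^3$. Since $p\nmid m'$, it follows that $b\neq0$.

Over a dense open subset of $\cS^m$, the components of $\Gamma$ are finite and flat, and each geometric fibre of its support has at most $m'$ points. Choose a closed fibre $S$ of $\cS\to M$ as in (F1) such that $S^m$ meets this subset, and let $W\subseteq S^m$ be the intersection. Choose a finite field $\F_Q$ over which $S$ and $W$ are defined. Let $\alpha\in H^2(S)$ be an eigenvector whose eigenvalue $\lambda$ is a unit at a place above $p$. Frobenius acts by $Q$ on the hyperplane class $h$ and by $Q^2$ on $H^4(S)$. Comparing eigenvalues gives
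\[ \alpha\cup h=0\qquad\text{and}\qquad\alpha\cup\alpha=0. \]

Restricted to $S^m\times S$, the correspondence $\Gamma$ sends $\alpha$ to a class $\beta\in H^2(S^m)$. As $H^1(S)=0$ and $\Gamma$ is symmetric, $\beta=\sum_i\mathrm{pr}_i^*\alpha'$ for some $\alpha'\in H^2(S)$. Restricting to the diagonal gives $m\alpha'=\gamma^*\alpha=b\alpha$. Therefore
\[ \beta^m=m!\,(b/m)^m\;\mathrm{pr}_1^*\alpha\cup\dots\cup\mathrm{pr}_m^*\alpha. \]
This is a nonzero eigenvector with eigenvalue $\lambda^m$. By (F2), applied over finite extensions of $\F_Q$, it remains nonzero on every dense open subset of $S^m$.

On the other hand, the generic fibre of $\Gamma$ over $W$ becomes a sum of rational points over a finite extension. So after shrinking $W$, there is a finite flat surjection $\pi:W'\to W$, with $W'$ smooth, over which $\Gamma$ is an integral combination of the graphs of maps $z_1,\dots,z_{m'}:W'\to S$. Then $\pi^*\beta=\sum_{j=1}^{m'}n_jz_j^*\alpha$ for some integers $n_j$. Each summand has square zero and $m>m'$, so $\pi^*\beta^m=0$. Since $\pi_*\pi^*=\deg\pi$, the class $\beta^m$ vanishes on $W$, a contradiction.
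\end{proof}

\section{Proofs of the Theorems}

\subsection{Proof of Theorem \ref{univ}}

After a Veronese embedding, $Z$ is cut out by quadrics. Since $\kappa$ is perfect, $Z^{(p)}$ is the conjugate of $Z$ by an automorphism of $\kappa$, so their closed points have the same degrees. Apply Proposition \ref{encode} with $m=m_p(Z)$, and then Lemma \ref{dict}. \qed

\subsection{Proof of Theorem \ref{unb}}

Take the surface $Z$ of Proposition \ref{surface}. Under the Veronese embedding of degree $p^3$, it is cut out by quadrics in $\PP^n$, where $n+1=\binom{p^3+3}{3}$. Proposition \ref{encode} gives a pair of type $(q,m)$ over a finitely generated extension of $\overline\F_p$, with $q$ independent of $m$. Lemma \ref{dict} finishes the proof in characteristic $p$.

By Lemma \ref{lift}, this pair lifts to a pair of type $(q,m)$ over a field $\tilde k\supseteq\C$, and its cyclic splitting fields lift too. Choose a subfield $k\subseteq\tilde k$, finitely generated over $\C$, over which the two classes are defined and killed by $p$, and over which the tower in (ii), the cyclic extensions, and their splittings are defined. If $F/k$ is a finite extension splitting both classes, then $F\otimes_k\tilde k$ is a product of fields splitting both. So $[F:k]$ satisfies $(*)$. The pair thus has type $(q,m)$ over $k$, and Lemma \ref{dict} applies again. \qed

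\subsection{Proof of Theorem \ref{three}}

By Lemma \ref{lift}, it suffices to treat characteristic $p$. Put
\[ k_0=\F_p((z)),\qquad k_1=k_0((b)),\qquad k_2=k_1((a)),\qquad k=k_2((t)). \]
Choose a nonsquare $\nu\in\F_p$, and set $f=z^p+z$ and $h=fb^{-1}+b^{-2}$. The algebras are
\[ D_0=[\,t^{-p}a^{-1}b^{-2},\,b),\qquad D_1=[\,h,\,a^2(1-\nu b^2)),\qquad D_2=[\,a^{-1}b^{-2},\,b). \]
The algebra $D_0$ is nonsplit by Lemma \ref{residue}, and $D_2$ is nonsplit over $k_2$ by Lemma \ref{pole}. Since $h$ has a pole of order 2 in $b$, we have $h\notin\wp(k_1)$. So $h$ defines an unramified extension of $k_2$ of degree $p$, from which an element of valuation 2 is not a norm. Hence $D_1$ is nonsplit over $k_2$. By (P3), all three are division algebras over $k$.

\medskip\noindent\emph{A common subfield over a quadratic extension.}
Let $\zeta^2=\nu$, so that $\zeta^p=-\zeta$. Adjoin to $k(\zeta)$ an element $\xi$ with $\xi^p=a(1+\zeta b)$. Then
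\[ a^{-1}b^{-2}\dlog b=\xi^{-p}(b^{-2}+\zeta b^{-1})\dlog b \]
is exact, so $D_0$ and $D_2$ split. The class of $D_1$ becomes that of
\[ h\dlog\frac{1-\zeta b}{1+\zeta b}=-2\zeta\bigl(b^{-1}+f+O(b)\bigr)\dlog b. \]
The first term is exact. The second has trivial class because $\zeta f=-\wp(\zeta z)$. The rest has trivial class because a power series in $b$ without constant term is a value of $\wp$. So $k(\zeta,\xi)$ is a maximal subfield of all three algebras over $k(\zeta)$.

\medskip\noindent\emph{No common subfield over $k$.}
Suppose that an extension of $k$ of degree $p$ splits all three algebras, and let $R/k_2$ be its residue field. By (P3), $R$ splits $D_1$ and $D_2$. By Lemma \ref{residue} applied to $D_0$, we have $da\wedge db=0$ in $\Omega^2_R$. So $R/k_2$ is inseparable, say $R=k_2(x^{1/p})$. The kernel of $\Omega^1_{k_2}\otimes R\to\Omega^1_R$ is spanned by $dx$, which must therefore lie in the span of $da$ and $db$. Hence $\partial/\partial z$ vanishes on $R^p=k_2^p(x)$.

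Give $R$ the $a$-adic valuation. Its residue field is purely inseparable over $k_1$, so $h$ still defines an unramified extension of degree $p$. Since $R$ splits $D_1$, the element $a$ cannot be a uniformizer. Thus $R/k_2$ is totally ramified, and $R=k_1((\xi))$ with
\[ \xi^p=a\bigl(g+O(a)\bigr),\qquad g\in k_1^\times. \]
As $\partial g/\partial z=0$, we have $g\in k_0^p((b))$. Principal units of $R$ are norms from unramified extensions, so the splitting of $D_1$ gives
\begin{equation}\label{norm}
[h\dlog\varphi]=0\ \text{ in }\Br(k_1),\qquad\text{where }\varphi=g^{-2}(1-\nu b^2).
\end{equation}
This form has order $\geq-2$ in $b$, and its differential is $b^{-1}dz\wedge\dlog\varphi$. By Lemma \ref{pole}, the differential has order $\geq0$, so $p$ divides the valuation of $g$. After multiplying $\xi$ by an element of $k_1^\times$, we may assume that $g=1+g_1b+g_2b^2+\cdots$ with $g_i\in k_0^p$.

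Now consider $D_2$. The form $\eta=gb^{-2}\dlog b\in\Omega^1_{k_1}$ is closed, and $a^{-1}b^{-2}\dlog b=\xi^{-p}\eta+\theta$ with $\theta$ of order $\geq0$ in $\xi$. By (P1), $[\xi^{-1}C\eta+\theta]=0$ over $R$. The differential of this form contains the term $\xi^{-1}C\eta\wedge\dlog\xi$, so Lemma \ref{pole} forces $C\eta=0$. In particular, $g_2=0$. Hence
\[ h\dlog\varphi=2\bigl(-g_1b^{-1}+(g_1^2-\nu-fg_1)+O(b)\bigr)\dlog b. \]
The first term is exact and the last has trivial class. So \eqref{norm} says that $[g_1^2-\nu-fg_1,b)$ is split, that is, $g_1^2-\nu-fg_1\in\wp(k_0)$. Writing $g_1=s^p$ with $s\in k_0$, we get
\[ s^2-\nu-fs^p\in\wp(k_0). \]
If $s$ has a pole of order $e\geq1$ in $z$, then the left side has a pole of order $pe-1$, because $pe-1>2e$ for $p\geq5$. This is impossible, as poles of elements of $\wp(k_0)$ have order divisible by $p$. So $s$ is integral. Reducing modulo $z$ gives $\bar s^2-\nu\in\wp(\F_p)=0$, contrary to the choice of $\nu$. \qed

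\section{Homogeneous Varieties}

\begin{proof}[Proof of Corollary \ref{homog}]
Take the pair of type $(q,m)$ over the finitely generated extension $k/\C$ from Section 5.2. Represent it by algebras $A,A'$ of degree $q$. For (a), let $X$ be the product of their Severi--Brauer varieties. It has points over exactly the fields that split both algebras.

For (b), let $Y$ be the variety of triples $(E,E',\phi)$, where $E\subseteq A$ and $E'\subseteq A'$ are \'etale subalgebras of dimension $q$ and $\phi:E\to E'$ is an isomorphism. It is homogeneous under $\PGL_1(A)\times\PGL_1(A')$, and geometrically it depends only on $q$. It has a point over any field splitting both algebras, and so over one of $p$-power degree. By (ii), it also has a point over an extension of degree $m$. Thus $\ind(Y)=1$.

Finally, suppose that $Y(K)\neq\varnothing$ with $[K:k]$ prime to $p$. The corresponding $K$-algebra $E$ is a product of fields splitting $A$ and $A'$. So $\dim_kE=q[K:k]$ satisfies $(*)$, and $[K:k]\geq m$.
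\end{proof}

The variety $X$ in (a) has zero-cycles of degree $qm'$ for every $m'$, but it has no effective ones when $m'<m$ is prime to $p$. So there is also no degree beyond which all zero-cycles on all forms of $\PP^{q-1}\times\PP^{q-1}$ are rationally equivalent to effective ones.

\section{Conclusions and an Open Question}

For one copy of $\PGL_q$, or one cyclic norm torus, the index of a torsor is the degree of a point. For two copies, the points that compute the index can have arbitrarily large degree, and they can encode the rational points of a projective variety.

Our arguments need $p$ to be odd, and we have made no attempt to minimize $q$. Since our torsors have index $q>1$, they say nothing about Serre's question. The smallest case remains unresolved.

\medskip\noindent\textbf{Open Question}: Is there a pair of type $(p,m)$ with $m>1$? If so, can $m$ be arbitrarily large?

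\medskip For cyclic algebras, the first part is Gordon-Sarney's question. When $p\geq5$, Theorem \ref{three} shows that no argument ruling out such pairs can extend to triples.

\end{document}
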